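\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ms}{M^*_{\mathrm{HYM}}}
\newcommand{\Mb}{\overline M_{\mathrm{HYM}}}
\newcommand{\Mh}{\widehat M_{\mathrm{HYM}}}
\newcommand{\Mmu}{M^{\mu ss}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ch}{Ch}
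\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Projectivity of the HYM compactification]{Projectivity of the gauge theoretic compactification of the moduli space of Hermitian-Yang-Mills connections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hermitian-Yang-Mills connections, Donaldson-Uhlenbeck compactification, Chow forms, theta functions}

\begin{abstract}
Greb, Sibley, Toma and Wentworth showed that the gauge theoretic compactification of the moduli space of Hermitian-Yang-Mills connections on a projective manifold is an algebraic space, and asked whether it is projective. We prove that it is, in every dimension, by attaching a Chow form to each ideal connection. The resulting embedding retains the nonreduced structure of the moduli space of stable bundles, extends to the space of all ideal connections, and exists for irrational polarisations as well. We also show that in each dimension at least three the comparison map from the slope compactification can have arbitrarily large fibres, and that the gauge theoretic compactification need not be the completion of any length metric.
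\end{abstract}
\maketitle

\section{Introduction}

A moduli space of Hermitian-Yang-Mills (HYM) connections on a projective manifold can be compactified by letting bundles degenerate to sheaves, or by letting connections bubble. The first procedure yields projective schemes. The second yields, to begin with, only a topological space. Over a surface, Jun Li \cite{Li} showed that this space is also projective (see \cite{Taj} for another proof). Here we prove the same in all dimensions.

Let $X$ be a connected projective manifold of dimension $n\ge2$ with a K\"ahler metric $\omega$. Fix a hermitian bundle $(E,h)$ of rank $r$ and a HYM connection $a_J$ on $\det E$, with associated holomorphic line bundle $\cJ$. Let $\Ms$ be the moduli space of irreducible HYM connections inducing $a_J$, which we assume nonempty. By \cite{Do87,UY} it is identified with the moduli space $M^s$ of slope stable holomorphic structures on $E$ with determinant $\cJ$.

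\subsection{Compactifications by ideal connections and by sheaves}
By work of Uhlenbeck, Tian \cite{Tian} and Bando--Siu \cite{BS}, a sequence in $\Ms$ subconverges to an \emph{ideal connection}. This amounts to a pair $(\cE,\cC)$ of a polystable reflexive sheaf and an effective cycle of codimension two. We write $\Mh$ for the set of gauge classes of ideal connections, and $\Mb\subset\Mh$ for the set of such limits.

Greb, Sibley, Toma and Wentworth \cite{GSTW} studied these spaces in what we call the \emph{polarised case}, where $\omega$ is a multiple of the Fubini-Study form of a projective embedding. They compared $\Mb$ with the closure $\overline M^\mu$ of the weak normalisation of $M^s$ in the projective moduli space $\Mmu$ of Greb--Toma \cite{GT}. Their main result \cite[Thm.~1.2, Cor.~1.3]{GSTW} constructs a finite surjection
\[
\overline\Phi:\overline M^\mu\longrightarrow\Mb
\]
and shows that the quotient structure on $\Mb$ is that of a reduced algebraic space. Chen and Wentworth \cite{CW} later obtained the topological compactification for all K\"ahler metrics, and the complex structure for multipolarisations.

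A finite quotient of a projective variety need not be a scheme. Accordingly, \cite[Sect.~1.6]{GSTW} asks whether $\Mb$ is a scheme or even projective. It also asks for examples in which $\overline\Phi$ is not injective, and whether $\Mb$ is a metric completion of $\Ms$.

\subsection{Projectivity}
We impose the following condition on the K\"ahler class.
\begin{itemize}
\item[$(*)$] There is a real ample class $L$ with $[\omega]^{n-1}\cdot D=L^{n-1}\cdot D$ for all divisors $D$.
\end{itemize}
This holds if $[\omega]$ lies in the real N\'eron-Severi space, and in particular in the polarised case. It holds for \emph{every} K\"ahler metric if $h^{2,0}(X)=0$ or if $X$ has Picard number one.

\begin{thm}[{\sc Projective embedding}]\label{thm:I}
Assume $(*)$. There are a finite dimensional vector space $W$ and an injective map $\Theta:\Mb\to\PP(W)$ with the following properties.
\begin{enumerate}
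\item The image of $\Theta$ is Zariski closed. A sequence in $\Mb$ converges to $p$ in the gauge theoretic sense if and only if its image converges to $\Theta(p)$.
\item On $M^s$, with its natural and possibly nonreduced structure, $\Theta$ is a locally closed algebraic embedding.
\end{enumerate}
Thus $\Mb$ carries the structure of a projective scheme containing $M^s$ as a dense open subscheme.
\end{thm}

The proof is independent of the construction of the complex structure in \cite{GSTW}. The next result settles the first question for that structure itself.

\begin{thm}[{\sc Projectivity in the polarised case}]\label{thm:II}
In the polarised case the following hold.
\begin{enumerate}
\item The complex space $\Mb$ of \cite[Thm.~1.2]{GSTW} is projective. More precisely, $\Theta$ is holomorphic on it and $\Theta^*\cO(1)$ is ample. A positive power of this line bundle pulls back under $\overline\Phi$ to a power of $\cO_{\Mmu}(1)$.
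\item $\Theta$ extends to a homeomorphism from the whole space $\Mh$ onto a Zariski closed subset of $\PP(W)$.
\end{enumerate}
\end{thm}

\subsection{The fibres of the comparison map}
On surfaces $\overline\Phi$ is bijective. In higher dimensions it was known that distinct points of $\Mmu$ can determine the same pair $(\cE,\cC)$ \cite[Ex.~3.3]{GRT}. The issue is whether this can happen for limits of stable bundles of one smooth type.

\begin{thm}[{\sc Large fibres}]\label{thm:III}
For every $n\ge3$ there is a polarised manifold $X$ of dimension $n$ with the following property. For every $k\geq1$ there is a choice of $(E,h,a_J)$ of rank two for which $\overline\Phi$ has a fibre with at least $\binom{2k}{k}$ points.
\end{thm}

\begin{cor}[{\sc Metric completions}]\label{cor:IV}
In these examples there is no length metric on $\Ms$ whose completion is $\Mb$. In particular, $\Mb$ is not the completion of the path metric defined by the $L^2$ inner product.
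\end{cor}

So Donaldson's description of the compactification over four-manifolds \cite{Do89} does not extend to higher dimensions in general.

\subsection{The Chow form of an ideal connection}
The known constructions restrict sheaves to finitely many well chosen curves. We use all complete intersection curves at once. Given a curve $C$ and a test bundle $G$ on it, we ask whether $\cE|_C\otimes G$ has cohomology. As $(C,G)$ varies, the answer is governed by one polynomial $\theta_\cE$. We multiply it by the Chow form of $\cC$, raised to the power $\rank G$. The product is unaffected by modifications of a sheaf in codimension three, and it is continuous under bubbling.

The prototype is Barth's curve of jumping lines \cite{Barth}. Hein \cite{Hein} generalised it to a finite morphism on moduli of rank two sheaves on surfaces, and theta functions on curves underlie \cite{Li,GT}. Writing Chow forms as determinants of Koszul complexes goes back to Cayley; see \cite{KM,GKZ}. Our test bundles come from \'Alvarez-C\'onsul and King \cite{AK}. The use of Quillen metrics along curves in this subject is due to Donaldson \cite{Do87}.

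\subsection{Open questions}
We do not treat K\"ahler classes that violate $(*)$, nor nonprojective K\"ahler manifolds. For the latter, the existence of a complex structure on $\Mb$ is posed as a conjecture even for surfaces in \cite[Sect.~6]{Zhou}.

\subsection{Organisation of the paper and conventions}
Section~\ref{sec:back} contains background and reduces $(*)$ to a multipolarisation. We construct $\Theta$ in Section~\ref{sec:chow} and prove its continuity in Section~\ref{sec:cont}. Theorems~\ref{thm:I} and~\ref{thm:II} are proved in Section~\ref{sec:proj}, and Theorem~\ref{thm:III} and its corollary in Section~\ref{sec:ex}.

Condition $(*)$ is assumed throughout. Stability of torsion free sheaves means slope stability, $\PP(W)$ is the space of lines in $W$, and convergence of currents is weak convergence.

\section{Ideal connections, reflexive sheaves, and curves}\label{sec:back}

\subsection{Ideal connections}
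We recall the following from \cite{Tian,BS}, as presented in \cite[Sects.~3.1--3.3]{GSTW}. An ideal connection $p=(A,\cC)$ consists of an effective $(n-2)$-cycle $\cC$ and a HYM connection $A$ on $(E,h)$, inducing $a_J$, with square integrable curvature. The connection is defined off
\[
\Sigma_p=|\cC|\cup S(A),
\]
where $S(A)$ is the set at which $|F_A|^2$ has nonzero $(2n-4)$-dimensional density. The closed current $\ch_2(A)$ is required to represent $\ch_2(E)+[\cC]$.

The holomorphic bundle defined by $A$ extends to a polystable reflexive sheaf $\cE$ with $\sing\cE=S(A)$. The metric extends smoothly wherever $\cE$ is locally free, $\ch_2(A)$ represents $\ch_2(\cE)$, and the pair $(\cE,\cC)$ determines $p$ up to gauge. Hence $\Mh$ is a subset of
\[
\cP=\left\{(\cE,\cC)\ \middle|\ \begin{array}{l}\cE\text{ polystable reflexive of rank }r,\ \det\cE\cong\cJ,\\ \cC\text{ effective},\ \ch_2(\cE)-[\cC]=\ch_2(E)\end{array}\right\}\Big/\cong .
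\]

\begin{defi}\label{def:conv}
A sequence $p_i=(A_i,\cC_i)$ \emph{converges} to $p=(A,\cC)$ if:
\begin{enumerate}
\item[(C1)] for every compact $K\subset X\setminus\Sigma_p$, the set $\Sigma_{p_i}$ misses $K$ for large $i$, and $A_i\to A$ in $C^\infty(K)$ after gauge transformations defined near $K$;
\item[(C2)] $\ch_2(A_i)-\cC_i\to\ch_2(A)-\cC$ as currents.
\end{enumerate}
\end{defi}

We use two compactness theorems. First, for any K\"ahler metric, every sequence in $\Ms$ has a convergent subsequence \cite[Thm.~4.3.3]{Tian}, \cite[Sects.~3.1, 3.2]{GSTW}. Second, in the polarised case, $\Mh$ carries a first countable, sequentially compact topology in which convergent sequences satisfy (C1) and (C2) \cite[Sects.~3.3, 3.5]{GSTW}. The second result enters only in Theorem~\ref{thm:II}(2).

\subsection{Change of polarisation}
Let $\mathcal R$ be the class of reflexive sheaves of rank $r$ and determinant $\cJ$ for which $\ch_2(\cE)-\ch_2(E)$ is the class of an effective cycle, possibly zero. The following lemma adapts the chamber argument of \cite[Sect.~6]{GT}.

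\begin{lemma}\label{lem:chamber}
The $\omega$-semistable members of $\mathcal R$ form a bounded family. There are very ample divisors $H_1,\dots,H_{n-1}$ such that, on $\mathcal R$, semistability, stability and polystability for $\omega$ agree with the same notions for the curve class $H_1\cdots H_{n-1}$.
\end{lemma}

\begin{proof}
Put $\alpha=L^{n-1}\in N_1(X)_{\mathbb R}$. By the Hodge index theorem, $L'\mapsto L'^{\,n-1}$ is a local diffeomorphism at $L$. So there is a ball $U$ about $\alpha$ such that each $\beta\in U$ equals $L_\beta^{n-1}$, with $L_\beta$ in a fixed compact set of ample classes. For a torsion free sheaf $F$ write
\[
\xi(F)=\frac{c_1(F)}{\rank F}-\frac{c_1(E)}r,\qquad \Delta(F)=c_1(F)^2-2\rank(F)\ch_2(F).
\]

Let $\cE\in\mathcal R$ and $\beta\in U$. Let $F_1\subset\cE$ be a nonzero saturated subsheaf of maximal $\beta$-slope, and let $F_2,F_3,\dots$ be the Harder-Narasimhan factors of $\cE/F_1$. Put $r_i=\rank F_i$, $\xi_i=\xi(F_i)$ and $\delta=\xi_1\cdot\beta\ge0$. Since $\xi_i\cdot\beta\le\delta$ and $\sum r_i\xi_i=0$, we have $|\xi_i\cdot\beta|\le r\delta$. Moreover
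\[
\sum\frac{\Delta(F_i)}{r_i}=\frac{\Delta(\cE)}r+\sum r_i\xi_i^2 .
\]
The Bogomolov inequality for K\"ahler classes \cite{BS} gives $\Delta(F_i)L_\beta^{n-2}\ge0$. Hence
\[
-\sum r_i\xi_i^2L_\beta^{n-2}\le \tfrac1r\Delta(\cE)L_\beta^{n-2}\le\tfrac1r\Delta(E)L_\beta^{n-2}.
\]
For a large constant $c$, the quadratic forms $c(\xi\cdot\beta)^2-\xi^2L_\beta^{n-2}$ are uniformly positive definite, again by the Hodge index theorem. Therefore $\|\xi_1\|\le c'(1+\delta)$, with $c'$ independent of $\cE$ and $\beta$. Shrink $U$ so that $c'\operatorname{diam}U\le\frac12$. If $\cE$ is $\beta'$-semistable for some $\beta'\in U$, then
\[
\delta\le\xi_1\cdot(\beta-\beta')\le\tfrac12(1+\delta).
\]
Thus $\delta\le1$, and $\xi_1$ lies in a fixed finite set $\Xi$ of rational classes.

Choose a rational ample class $H$ close to $L$. For the $\alpha$-semistable members of $\mathcal R$, the maximal $H$-slope and $c_2\cdot H^{n-2}$ are bounded above. Reflexive sheaves of fixed rank and $c_1$ satisfying such bounds form a bounded family \cite{Mar}, \cite[Thm.~4.4]{Lan}.

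Since $\Xi$ is finite and rational, there are rational $\beta$ arbitrarily close to $\alpha$ such that $\xi\cdot\beta$ and $\xi\cdot\alpha$ have the same sign, or both vanish, for all $\xi\in\Xi$. If $\cE\in\mathcal R$ is semistable for one of $\alpha,\beta$, the bound on $\xi_1$ shows that it is semistable for the other. It also shows that the saturated subsheaves with the same slope as $\cE$ are the same for both. So stability and polystability agree too. Finally, solve $\beta=H^{n-2}H'$. The class $H'$ is rational and close to $L$, hence ample. Take for the $H_j$ multiples of $H,\dots,H,H'$.
\end{proof}

We fix such $H_j$ and put $\cO(1)=\cO_X(H_1)$. In the polarised case we take every $H_j$ to be the hyperplane class $H$.

\subsection{Restriction to curves}
Let $\mathcal S$ be the set of stable summands of the sheaves occurring in $\cP$. It is bounded, by Lemma~\ref{lem:chamber} and Grothendieck's lemma \cite[Lemma 1.7.9]{HL}. Given positive integers $d_1,\dots,d_{n-1}$, put
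\[
\cL_j=\cO_X(d_jH_j),\qquad T_1=\bigoplus_jH^0(X,\cL_j).
\]
For $f=(f_j)\in T_1$ let $C_f$ be the common zero scheme of the $f_j$.

\begin{lemma}\label{lem:restr}
The $d_j$ can be chosen so that the following holds. For every finite subset $\mathcal S_0\subset\mathcal S$ and every subvariety $Z$ of codimension at least two, there is a smooth connected curve $C_f$, missing $Z$ and the singular sets of the members of $\mathcal S_0$, such that:
\begin{enumerate}
\item the members of $\mathcal S_0$ restrict to stable, pairwise nonisomorphic bundles on $C_f$;
\item $H^1(X,\mathcal End\,\cE)\to H^1(C_f,\mathcal End\,\cE|_{C_f})$ is injective for each locally free $\cE\in\mathcal S_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We choose the $d_j$ in turn. Let $X'$ be a smooth intersection of the first $j-1$ hypersurfaces, so that $\dim X'\ge2$. For general $X'$, the sheaves $\cE$ and $\mathcal Hom(\cE,\cE')$ with $\cE,\cE'\in\mathcal S_0$ restrict to reflexive sheaves \cite[Cor.~1.1.14]{HL}. As $X'$ and $\mathcal S_0$ vary, these restrictions form a bounded family.

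Langer's theorem \cite[Thm.~5.2]{Lan} states that a sheaf on $X'$ that is stable for $H_j\cdots H_{n-1}$ restricts to a stable sheaf on every smooth member of $|d_jH_j|$ on which it stays torsion free, once $d_j$ exceeds a bound depending only on its rank and discriminant. So one value of $d_j$ serves for the whole family.

Each of our reflexive sheaves $\mathcal G$ on $X'$ is the kernel of a map $\cO_{X'}(k_0)^{N_0}\to\cO_{X'}(k_1)^{N_1}$ with bounded $k_0,k_1$, as one sees by dualising a presentation of $\mathcal G^\vee$. Kodaira vanishing then gives $H^1(X',\mathcal G(-d_jH_j))=0$ for uniformly large $d_j$. So at each step restriction is surjective on $H^0(\mathcal G)$ and injective on $H^1(\mathcal G)$. This gives (2). It also shows that an isomorphism $\cE|_{C_f}\cong\cE'|_{C_f}$ lifts to a nonzero map $\cE\to\cE'$. Such a map between stable reflexive sheaves of equal slope is an isomorphism.
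\end{proof}

\subsection{Theta functions}
Fix such $d_j$. All the restrictions $\cE|_{C_f}$ with $(\cE,\cC)\in\cP$ and $C_f$ a smooth curve missing $\sing\cE$ have the same Hilbert polynomial $P$. We regard them as one-dimensional sheaves on $X$. The semistable ones define points of Simpson's moduli scheme $M_X(P)$, which does not depend on $f$.

\begin{thm}[\'Alvarez-C\'onsul--King {\cite[Sect.~7]{AK}}]\label{thm:AK}
There are integers $l<m$ and $a,b>0$ with $bP(l)=aP(m)$, and elements $\varphi_0,\dots,\varphi_s$ of
\[
T_2=\Hom\bigl(\cO(l)^b,\cO(m)^a\bigr),
\]
with the following property. Every semistable sheaf $\mathcal G$ on $X$ with Hilbert polynomial $P$ is $l$-regular, and the determinants of the maps
\[
\varphi_i:H^0(\mathcal G(l))^b\longrightarrow H^0(\mathcal G(m))^a
\]
are the homogeneous coordinates of a closed embedding of schemes $M_X(P)\hookrightarrow\PP^s$.
\end{thm}

Since $P(m)>P(l)>0$, the integer $e=b-a$ is positive. Replacing the $\varphi_i$ by all the sums $\varphi_i\oplus\varphi_j$, we may assume $e\ge2$.

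\section{The Chow form of a pair}\label{sec:chow}

\subsection{The construction}
Let $T=T_1\times T_2$, a vector space with points $t=(f,\varphi)$. On $X\times T$ consider the complex of vector bundles
\[
\cK=\Kos(f)\otimes\bigl[\cO(l)^b\xrightarrow{\ \varphi\ }\cO(m)^a\bigr].
\]
The Koszul complex of $f$ sits in degrees $1-n,\dots,0$, and the second factor in degrees $0,1$. The terms $\cK^i$ are pulled back from $X$, and the differential is linear in $t$.

For a coherent sheaf $F$ on $X$, the complex $R(F)=Rp_{T*}(p_X^*F\otimes\cK)$ is perfect, with derived fibres $R\Gamma(X,F\otimes\cK_t)$. We call $F$ \emph{tame} if $R(F)$ is exact at the generic point of $T$. In that case, following \cite{KM}, we define a divisor
\[
D(F)=\sum_\Gamma\ \sum_i(-1)^{i+1}\operatorname{length}_{\cO_{T,\Gamma}}\bigl(\mathcal H^i(R(F))_\Gamma\bigr)\cdot\Gamma,
\]
where $\Gamma$ runs over the prime divisors of $T$. It is the divisor of a rational function $\theta_F$, unique up to a scalar.

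For an irreducible subvariety $Z\subset X$ let $I_Z=\{(x,t):x\in Z\cap C_f\}$. This is a vector bundle over $Z$, and
\begin{equation}\label{eq:dim}
\dim I_Z=\dim T+1-\operatorname{codim}Z.
\end{equation}
If $Z$ has codimension two, let $\Ch(Z)$ be the push-forward of the cycle $I_Z$ to $T$.

Let $Z'\neq Z$ be another such subvariety. General $f_1,\dots,f_{n-2}$ cut $Z$ and $Z'$ in disjoint nonempty finite sets. We can choose $f_{n-1}$ to vanish at a point of the first set and at no point of the second. This shows that $\Ch(Z)$ is a positive multiple of a prime divisor, and that this divisor determines $Z$. Extending linearly, we obtain an injective map $\cC\mapsto\Ch(\cC)$ on cycles. For effective $\cC$ the divisor $\Ch(\cC)$ is defined by the classical Chow form $\Res_\cC(f)$, which vanishes exactly when $C_f$ meets $|\cC|$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item If two terms of an exact sequence $0\to F'\to F\to F''\to0$ are tame, so is the third, and $D(F)=D(F')+D(F'')$. Direct summands of tame sheaves are tame.
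\item A sheaf $Q$ supported in codimension at least two is tame, and $D(Q)=-e\Ch(\cC_Q)$, where $\cC_Q$ is its support cycle in codimension two.
\item If $F$ is torsion free, then $H^i(X,F\otimes\cK_t)=0$ for $i\ne0,1$ and all $t$ outside a closed subset of codimension at least two.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the long exact cohomology sequence.

For (2) we may assume, by (1), that $Q$ is torsion free of rank one on an irreducible $Z$. The complex $p_X^*Q\otimes\Kos(f)$ resolves the pull-back of $Q$ to $I_Z$. So $R(Q)$ is supported on the image of $I_Z$. By \eqref{eq:dim}, $Q$ is tame, and $D(Q)=0$ if $\operatorname{codim}Z\ge3$. Suppose $\operatorname{codim}Z=2$, and write $\Ch(Z)=\nu\Gamma$. At the generic point of $\Gamma$ the complex $R(Q)$ has the form $[M^b\to M^a]$, where $M$ has length $\nu$. Hence $D(Q)=(a-b)\nu\Gamma$.

For (3) we claim that each of the following conditions holds outside codimension two in $T$:
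\begin{enumerate}
\item[(a)] $\dim C_f=1$, and $C_f\cap\sing F$ is finite;
\item[(b)] $F$ has projective dimension at most one at every point of $C_f$;
\item[(c)] $\varphi$ is surjective at the generic points of $C_f$.
\end{enumerate}
If (a) fails, some $f_j$ vanishes on a positive dimensional component of the intersection of $X$, or of $\sing F$, with $\{f_1=\dots=f_{j-1}=0\}$. For fixed $f_1,\dots,f_{j-1}$, this confines $f_j$ to finitely many linear subspaces of codimension at least two, since $\cL_j$ is very ample. The locus where $F$ has projective dimension at least two has codimension at least three, by the Auslander-Buchsbaum formula. So the claim for (b) follows from \eqref{eq:dim}. For (c), fix $f$ and one point on each component of $C_f$. Failure of surjectivity at a given point has codimension $e+1$ in $T_2$.

Now assume (a)--(c). Near a point of $C_f$ choose a free resolution $0\to V_1\to V_0\to F\to0$. The map $V_1|_{C_f}\to V_0|_{C_f}$ is injective at the generic points of the Cohen-Macaulay curve $C_f$, and hence injective. Therefore $F\otimes\cK_t$ is quasi-isomorphic to
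\begin{equation}\label{eq:two}
\bigl[F|_{C_f}(l)^b\longrightarrow F|_{C_f}(m)^a\bigr].
\end{equation}
The kernel of this map is supported on a curve, and its cokernel has finite support. So the hypercohomology lies in degrees $0$ and $1$.
\end{proof}

\subsection{Flat families}
For a flat family $\mathscr F$ over $S$ and $u\in K(X)$, let $\lambda_{\mathscr F}(u)=\det Rp_{S*}(\mathscr F\otimes p_X^*u)$. Put
\[
u=\sum_i(-1)^{i+1}[\cK^i],\qquad v=\sum_i(-1)^{i+1}\,i\,[\cK^i].
\]

\begin{prop}\label{prop:fam}
Let $\mathscr F$ be a flat family of tame torsion free sheaves $F_s$ over a connected scheme $S$ of finite type, and let $N=\chi(F_s\cdot v)$. There is a section
\[
\vartheta\in H^0\bigl(S,\lambda_{\mathscr F}(u)\bigr)\otimes\C[T]_N,
\]
compatible with base change and isomorphisms, whose value at each closed point $s$ is a nonzero multiple of $\theta_{F_s}$. Hence $s\mapsto[\theta_{F_s}]$ is a morphism $S\to\PP(\C[T]_N)$ under which $\cO(1)$ pulls back to $\lambda_{\mathscr F}(u)$. The degree $N$ depends only on $\ch_0$, $\ch_1$ and $\ch_2$ of $F_s$.
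\end{prop}

\begin{proof}
Let $R$ be the derived direct image of $\mathscr F\otimes\cK$ on $S\times T$. It is perfect, of Euler characteristic zero. Filter $\cK$ first by the degree in its second factor, and then by Koszul degree. By the additivity of determinants \cite{KM}, this identifies $(\det R)^{-1}$ with the pull-back of $\lambda_{\mathscr F}(u)$.

Let $U\subset S\times T$ be the open set where the fibres of $R$ have cohomology only in degrees $0$ and $1$. Locally on $U$, the complex $R$ is a map between two free modules of equal rank. The determinants of these maps glue to the canonical section $\vartheta$ of $(\det R)^{-1}$ on $U$.

By Lemma~\ref{lem:basic}(3), the complement of $U$ has codimension at least two in every fibre of the smooth morphism $S\times T\to S$. So $\cO_{S\times T}$ has depth at least two along it, and $\vartheta$ extends uniquely to $S\times T$. On $\{s\}\times T$ its divisor is $D(F_s)$, as one checks in codimension one.

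For $z\in\C^*$, multiplication by $z^i$ on $\cK^i$ is an isomorphism $\cK_t\to\cK_{zt}$. It preserves the canonical section, and it acts on $\lambda_{\mathscr F}(u)$ by $z^N$. Hence $\vartheta$ is homogeneous of degree $N$ in $t$.

Finally, $v$ is minus the derivative at $z=1$ of
\[
\sum_i(-z)^i[\cK^i]=\bigl(b[\cO(l)]-za[\cO(m)]\bigr)\prod_{j=1}^{n-1}\bigl(1-z^{-1}[\cL_j^{-1}]\bigr).
\]
Every term of the derivative contains at least $n-2$ factors of rank zero. So $\ch(v)$ vanishes in degrees below $n-2$, and Riemann-Roch gives the last assertion.
\end{proof}

\begin{lemma}\label{lem:slice}
Let $C_f$ be a smooth curve. Let $\mathscr F$ be a flat family of torsion free sheaves that are locally free along $C_f$ and restrict to semistable bundles on it with Hilbert polynomial $P$. Then these sheaves are tame. Up to an isomorphism of line bundles on $S$ that is independent of $\varphi$,
\[
\vartheta(f,\varphi)=\det\Bigl(\varphi:\ p_{S*}\bigl(\mathscr F|_{C_f}(l)\bigr)^b\longrightarrow p_{S*}\bigl(\mathscr F|_{C_f}(m)\bigr)^a\Bigr).
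\]
\end{lemma}

\begin{proof}
The terms of \eqref{eq:two} have no higher cohomology, by $l$-regularity. So the displayed map represents $R$ on $S\times\{f\}\times T_2$. At each $s$ it is invertible for some $\varphi_i$, by Theorem~\ref{thm:AK}, which proves tameness. The identification of the determinant lines involves only the Koszul differential, and so does not depend on $\varphi$.
\end{proof}

\subsection{Separation of points and tangent vectors}
By Lemmas~\ref{lem:restr} and~\ref{lem:slice}, the sheaf $\cE$ of each pair $p=(\cE,\cC)\in\cP$ is tame. We define
\[
D(p)=D(\cE)+e\Ch(\cC),\qquad \theta_p=\theta_\cE\cdot\Res_\cC^{\,e}.
\]
Let $F$ be a semistable sheaf of rank $r$ with $\det F\cong\cJ$ and $\ch_2(F)=\ch_2(E)$. Let $\Gr F$ be the graded sheaf of a Jordan-H\"older filtration, and put
\[
\gamma(F)=\bigl((\Gr F)^{\vee\vee},\ \cC_{(\Gr F)^{\vee\vee}/\Gr F}\bigr)\in\cP .
\]
Lemma~\ref{lem:basic} shows that $F$ is tame and that
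\begin{equation}\label{eq:gamma}
D(F)=D(\gamma(F)).
\end{equation}

Conversely, let $p=(\cE,\cC)\in\cP$. Take successive kernels of nonzero maps to sheaves $\cO_Z(k)$, where $Z$ runs through the components of $\cC$ with multiplicity and $k\gg0$. This produces $F\subset\cE$ such that $\cE/F$ has codimension at least two and support cycle $\cC$. Then $D(p)=D(F)$ and $\ch_i(F)=\ch_i(E)$ for $i\le2$. By Proposition~\ref{prop:fam}, all the $\theta_p$ are therefore homogeneous polynomials of one degree $N$. We set $W=\C[T]_N$ and
\[
\Theta:\cP\longrightarrow\PP(W),\qquad p\longmapsto[\theta_p].
\]

\begin{prop}\label{prop:inj}
The map $\Theta$ is injective. Moreover, let $\cE\in M^s$, and let $\mathscr E$ be a nontrivial first order deformation of $\cE$. Then the morphism $\operatorname{Spec}\C[\epsilon]\to\PP(W)$ defined by $\mathscr E$ is nonconstant.
\end{prop}

\begin{proof}
Suppose that $\Theta(\cE,\cC)=\Theta(\cE',\cC')$. Apply Lemma~\ref{lem:restr} to the stable summands of $\cE$ and $\cE'$, with $Z=|\cC|\cup|\cC'|$. For the resulting $f$, the numbers $\Res_\cC(f)$ and $\Res_{\cC'}(f)$ are nonzero. So $\theta_\cE(f,\cdot)$ and $\theta_{\cE'}(f,\cdot)$ are proportional. By Lemma~\ref{lem:slice} and Theorem~\ref{thm:AK}, the polystable bundles $\cE|_{C_f}$ and $\cE'|_{C_f}$ define the same point of $M_X(P)$. They are thus isomorphic, and Lemma~\ref{lem:restr}(1) gives $\cE\cong\cE'$. Cancelling $D(\cE)$ leaves $\Ch(\cC)=\Ch(\cC')$, so $\cC=\cC'$.

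For the second assertion, apply Lemma~\ref{lem:restr} to $\cE$. The deformation $\mathscr E|_{C_f}$ has nonzero class in
\[
H^1(C_f,\mathcal End\,\cE|_{C_f})\subset\Ext^1_X(\cE|_{C_f},\cE|_{C_f}).
\]
The right hand side is the tangent space of $M_X(P)$ at the stable point $\cE|_{C_f}$. By Lemma~\ref{lem:slice} and Theorem~\ref{thm:AK}, the morphism $[\vartheta(f,\varphi_0):\dots:\vartheta(f,\varphi_s)]$ is nonconstant. It is a linear projection of the morphism in the statement.
\end{proof}

\begin{rem}
In the polarised case, Proposition~\ref{prop:fam} and \eqref{eq:gamma} show that $\lambda(u)$ is generated by invariant sections on the scheme of semistable quotients itself. The semiampleness theorems of \cite{GT,Pav} pass to its weak normalisation when $n\geq 3$. We avoid this because we extend sections across subsets of $S\times T$ that are small in the direction of $T$.
\end{rem}

\section{Continuity of $\Theta$}\label{sec:cont}

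\begin{thm}\label{thm:cont}
If $p_i\to p$ in the sense of Definition~\ref{def:conv}, then $\Theta(p_i)\to\Theta(p)$.
\end{thm}

\subsection{The family of smooth curves}
Let $T^\circ\subset T$ be the open set where $C_f$ is a smooth curve and $\varphi$ is surjective along $C_f$.

\begin{lemma}\label{lem:disc}
The set $T\setminus T^\circ$ contains at most one prime divisor.
\end{lemma}

\begin{proof}
Consider the pairs $(x,f)$ with $f(x)=0$ and $df_1,\dots,df_{n-1}$ linearly dependent at $x$. Since the $\cL_j$ are very ample, these form a fibre bundle over $X$ with irreducible fibres. So the set of $f$ for which $C_f$ is not a smooth curve is irreducible. For a smooth curve $C_f$, the $\varphi$ that fail to be surjective somewhere on it have codimension at least $e\ge2$.
\end{proof}

Let $\pi:\mathscr Y\to T^\circ$ be the universal curve, and $q:\mathscr Y\to X$ the other projection. The map $\pi$ is smooth and proper. The map $q$ is a submersion, since $\mathscr Y$ is open in the vector bundle $I_X$. Over $T^\circ$ the complex $\cK$ is quasi-isomorphic to $G=\ker(\varphi|_{\mathscr Y})$, a bundle of rank $e$ on $\mathscr Y$. Fix a hermitian metric on $G$ and a K\"ahler metric on $\mathscr Y$.

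\subsection{The Quillen metric}
Let $p=(A,\cC)$ be an ideal connection with sheaf $\cE$. Let $T_p\subset T^\circ$ be the open set where $C_f$ misses $\sing\cE$. Its complement has codimension at least two, by \eqref{eq:dim}. Over $T_p$ we have $R(\cE)=R\pi_*(q^*\cE\otimes G)$, and $q^*\cE\otimes G$ is a smooth hermitian holomorphic bundle. So $(\det R(\cE))^{-1}$ carries a Quillen metric. Put
\[
\tau_p=\log\|\vartheta\|^2 .
\]
We need two standard facts.

First, $\vartheta(t)\ne0$ exactly when the operator $\bar\partial$ of $\cE\otimes G$ on $C_f$ is invertible. In that case $\|\vartheta(t)\|^2$ is the zeta regularised determinant of $\bar\partial^*\bar\partial$. It is gauge invariant, and depends continuously on $t$ and on the connection in the $C^\infty$ topology \cite{Qui}.

Second, by the curvature theorem of Bismut, Gillet and Soul\'e \cite[Thm.~0.1]{BGS}, the Chern form of the Quillen metric is the $(1,1)$-component of $-\pi_*\bigl(\operatorname{Td}(T_\pi)\ch(G)\,q^*\ch(A)\bigr)$. The rank of $A$ is $r$, and $\operatorname{tr}F_A=F_{a_J}$. So this form equals
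\begin{equation}\label{eq:curv}
\Omega-e\,\pi_*q^*\ch_2(A),
\end{equation}
where $\Omega$ is a smooth form on $T^\circ$ that does not depend on $p$.

\subsection{Proof of Theorem \ref{thm:cont}}
Since $\PP(W)$ is compact, we may assume that $\Theta(p_i)$ converges to some $[\theta']$, with divisor $D'$. Then $D(p_i)\to D'$ as currents. We must show that $D'=D(p)$. The two divisors have the same degree. By Lemma~\ref{lem:disc}, it therefore suffices to compare their multiplicities along each prime divisor $\Gamma$ that meets $T^\circ$.

\medskip\noindent{\bf Step 1: a test form.}
Let $\Lambda\subset T$ be the union of $\Gamma$, $|D'|$, $|D(p)|$, and the set of $t$ for which $C_f$ meets $\Sigma_p$. This is a proper subvariety. Around a general point of $\Gamma$ choose a polydisc $O\subset T^\circ$, with coordinates $(z,w)\in\C\times\C^{\dim T-1}$, such that $O\cap\Lambda=\{z=0\}$. Let
\[
\psi=\chi(z)\rho(w),
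\]
where $\chi$ is a compactly supported function equal to $1$ near $0$, and $\rho$ is a compactly supported form of top degree in $w$ with integral $1$. Then $\langle D',\psi\rangle$ and $\langle D(p),\psi\rangle$ are the multiplicities in question.

The form $dd^c\psi=dd^c\chi\wedge\rho$ is supported in a compact subset $K'$ of $O\setminus\Lambda$. The curves parametrised by $K'$ sweep out a compact subset of $X\setminus\Sigma_p$, and on these curves the operators $\bar\partial$ belonging to $p$ are invertible. By (C1), those belonging to $p_i$ are defined and invertible for large $i$, and
\begin{equation}\label{eq:unif}
\tau_{p_i}\longrightarrow\tau_p\quad\text{uniformly on }K'.
\end{equation}

\medskip\noindent{\bf Step 2: an identity.}
Since $\pi$ is proper and $q$ is a submersion, $\widehat\psi=q_*\pi^*\psi$ is a smooth $(n-2,n-2)$-form on $X$. Let $p'=(A',\cC')$ be $p$, or $p_i$ with $i$ large, and let $\cE'$ be its sheaf. We claim that
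\begin{equation}\label{eq:key}
\langle D(p'),\psi\rangle=\int\tau_{p'}\,dd^c\psi+\int\Omega\wedge\psi-e\,\bigl\langle\ch_2(A')-\cC',\widehat\psi\,\bigr\rangle,
\end{equation}
where $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$.

The complement of $T_{p'}$ has codimension at least two. So for almost every $w_0$ the disc $\{w=w_0\}$ lies in $T_{p'}$ and is not contained in $|D(\cE')|$. On each such disc apply the Poincar\'e-Lelong formula to $\vartheta$, with the test function $\chi$ and the Chern form \eqref{eq:curv}. Then integrate against $\rho$. Fubini's theorem applies, because $\ch_2(A')$ has $L^1$ coefficients, $q$ is a submersion, and $\tau_{p'}$ is continuous on $K'$. We obtain
\[
\langle D(\cE'),\psi\rangle=\int\tau_{p'}\,dd^c\psi+\int\Omega\wedge\psi-e\int_X\ch_2(A')\wedge\widehat\psi .
\]
For each component $Z$ of $\cC'$, the definition of $\Ch(Z)$ gives
\[
\langle\Ch(Z),\psi\rangle=\int_{q^{-1}(Z)}\pi^*\psi=\int_Z\widehat\psi .
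\]
Adding $e\langle\Ch(\cC'),\psi\rangle$ to both sides proves \eqref{eq:key}.

\medskip\noindent{\bf Step 3: the limit.}
By \eqref{eq:unif} and (C2), the right hand side of \eqref{eq:key} for $p_i$ converges to that for $p$. Hence $\langle D',\psi\rangle=\langle D(p),\psi\rangle$.\qed

\section{A projective structure on $\Mb$}\label{sec:proj}

\subsection{Proof of Theorem \ref{thm:I}}
The map $\Theta$ is injective by Proposition~\ref{prop:inj}.

\medskip\noindent{\bf Step 1: the image.}
The bundles in $M^s$ form a bounded family by Lemma~\ref{lem:chamber}. By Lemma~\ref{lem:restr}, a bundle of this smooth type and determinant is stable if and only if its restriction to some smooth $C_f$ is stable. So stability is a Zariski open condition. The smooth type is locally constant in families. Thus $M^s$ is an open subspace of finite type in the algebraic space of simple bundles with determinant $\cJ$ \cite{AlK}, and its analytification is the usual complex space \cite{Miy}.

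Universal families exist \'etale locally on $M^s$. By Proposition~\ref{prop:fam} they define a morphism $\Theta:M^s\to\PP(W)$, whose image is constructible. Its Euclidean closure is therefore Zariski closed. By Uhlenbeck-Tian compactness and Theorem~\ref{thm:cont}, this closure is exactly $\Theta(\Mb)$.

\medskip\noindent{\bf Step 2: the topology.}
One implication in (1) is Theorem~\ref{thm:cont}. For the other, suppose that $p_i,p\in\Mb$ and $\Theta(p_i)\to\Theta(p)$. First let $p_i\in\Ms$. Every subsequence has a convergent subsequence, whose limit is $p$ by continuity and injectivity. So $p_i\to p$.

In general, write $p_i=\lim_jp_{ij}$ with $p_{ij}=[A_{ij}]\in\Ms$. For every sufficiently rapidly growing sequence $j(i)$ we have $\Theta(p_{i,j(i)})\to\Theta(p)$, and hence $p_{i,j(i)}\to p$. This gives (C2) for the $p_i$.

Let $K\subset X\setminus\Sigma_p$ be compact, and let $K_1\subset X\setminus\Sigma_p$ be a compact neighbourhood of $K$. For large $i$, the curvatures of the $A_{ij}$ are bounded on $K_1$ as $j\to\infty$, since otherwise some choice of $j(i)$ would contradict $p_{i,j(i)}\to p$. So $F_{A_i}$ and the current $\ch_2(A_i)-\cC_i$ are bounded on the interior of $K_1$. Neither $S(A_i)$ nor $\cC_i$ can then meet this interior. Thus $A_{ij}\to A_i$ up to gauge near $K$, and (C1) for the $p_i$ follows from (C1) for the $p_{i,j(i)}$.

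\medskip\noindent{\bf Step 3: the scheme structure.}
By Step 2, applied with $K=X$, the map $\Theta$ is a homeomorphism from $M^s$ onto its image. This image is locally compact, so it is open in its closure. Being constructible, it is Zariski open in its closure. By Proposition~\ref{prop:inj}, $\Theta$ is injective on Zariski tangent spaces. It is therefore a locally closed embedding of complex spaces, and hence of algebraic spaces. The scheme theoretic closure of $M^s$ in $\PP(W)$ is the required projective scheme.\qed

\subsection{Proof of Theorem \ref{thm:II}}
We recall the constructions of \cite[Sects.~2.6--2.8, 4.1, 5.1]{GSTW}. Let $\cZ$ be the weak normalisation of the scheme of semistable quotients with the Chern classes of $E$ and determinant $\cJ$. It carries an action of a group $\mathsf{SL}(V)$, a universal family, and the line bundle $\mathscr L_{n-1}=\lambda(u_{n-1})$, where
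\[
u_{n-1}=-r[\cO_H]^{n-1}+\chi\bigl(E\cdot[\cO_H]^{n-1}\bigr)[\cO_x].
\]
By definition,
\[
\Mmu=\operatorname{Proj}\bigoplus_kH^0(\cZ,\mathscr L_{n-1}^k)^{\mathsf{SL}(V)},
\]
and $\cZ\to\Mmu$ is surjective. The comparison map is $\overline\Phi([F])=\gamma(F)$. A function on an open subset of $\Mb$ is holomorphic if and only if its pull-back to $\overline M^\mu$ is.

\begin{proof}[Proof of (1)]
By Proposition~\ref{prop:fam} and \eqref{eq:gamma}, the map $F\mapsto\Theta(\gamma(F))$ on $\cZ$ is given by the coefficients of $\vartheta$. These are invariant sections of $\lambda(u)$ without common zeros.

Let $d=\prod d_j$. Modulo classes of points, $u=-ed\,[\cO_H]^{n-1}$. So $ru-ed\,u_{n-1}$ is a combination of classes of points. It has degree zero, because $\chi(F\cdot u)=\chi(F\cdot u_{n-1})=0$ for $F$ in $\cZ$. Since the determinant is fixed, $\lambda([\cO_x])$ does not depend on $x$. Therefore
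\[
\lambda(u)^r\cong\mathscr L_{n-1}^{ed}.
\]
The isomorphism respects the linearisations, as $\cZ$ is reduced and $\mathsf{SL}(V)$ is connected without characters.

The monomials of a suitable degree in the coefficients of $\vartheta$ are thus sections of a power of $\cO_{\Mmu}(1)$. They have no common zero, since $\cZ\to\Mmu$ is surjective. So
\begin{equation}\label{eq:factor}
[F]\longmapsto\Theta(\gamma(F))\quad\text{is a morphism }\Mmu\to\PP(W),
\end{equation}
and a power of $\cO(1)$ pulls back to a power of $\cO_{\Mmu}(1)$. In particular $\Theta\circ\overline\Phi$ is holomorphic, and hence so is $\Theta$. An injective holomorphic map from a compact complex space to $\PP(W)$ is finite. By GAGA its source is projective and $\Theta^*\cO(1)$ is ample.
\end{proof}

\begin{proof}[Proof of (2)]
The space $\Mh$ is first countable and sequentially compact. By Theorem~\ref{thm:cont} and Proposition~\ref{prop:inj}, $\Theta$ is continuous, injective and closed on it. So $\Theta$ is a homeomorphism onto a compact set, and it remains to show that this set is constructible.

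The sheaves occurring in $\cP$ are bounded, and the cycles have bounded degree by the Bogomolov inequality. Take direct sums of flat families of stable reflexive sheaves, and combine them with Chow varieties. In this way $\cP$ is exhausted by finitely many algebraic families $(\cE_s,\cC_s)$ of its elements, over smooth varieties $S$. On each of them $s\mapsto[\theta_{\cE_s}\Res_{\cC_s}^e]$ is a morphism, by Proposition~\ref{prop:fam}.

After stratifying $S$, we may assume that the open sets $X_s=X\setminus(|\cC_s|\cup\sing\cE_s)$ form a topological fibre bundle over $S$ \cite[Cor.~5.1]{Ver}. By the existence of admissible Hermitian-Einstein metrics \cite{BS}, a pair belongs to $\Mh$ exactly when there is a smooth isomorphism $\cE_s|_{X_s}\cong E|_{X_s}$ whose determinant is a holomorphic isomorphism onto $\cJ$. By homotopy invariance, this condition is locally constant in $s$. Hence $\Theta(\Mh)$ is a finite union of images of varieties.
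\end{proof}

\section{The fibres of $\overline\Phi$}\label{sec:ex}

\subsection{The manifold}
Let $n\ge3$. Let $Y'\to Y$ be a connected \'etale double cover of abelian varieties of dimension $n-2$, and let $\eta\not\cong\cO_Y$ be the associated line bundle of order two. The involution $\sigma=\operatorname{diag}(1,1,-1)$ of $\PP^2$ fixes a line $\ell$ pointwise. Let $\mathbb Z/2$ act on $\PP^2\times Y'$ by $\sigma$ and the deck transformation, and put
\[
X=(\PP^2\times Y')/(\mathbb Z/2).
\]
This is the projective bundle of $\cO\oplus\cO\oplus\eta$ over $Y$. Each $x\in\ell$ gives a section $Z_x\cong Y$.

A $\sigma$-linearised sheaf $F$ on $\PP^2$ pulls back to the product and descends to a sheaf $\widetilde F$ on $X$. This operation is exact and preserves flat families. The two linearisations of the skyscraper sheaf at $x\in\ell$ give $\cO_{Z_x}$ and $\eta|_{Z_x}$.

Let $\zeta$ be the class induced by $\cO_{\PP^2}(1)$. Let $H_Y$ be ample on $Y$, and put $\nu=H_Y^{n-2}$. We polarise $X$ by a very ample multiple $H$ of $2\nu\zeta+H_Y$. Every divisor class has the form $j\zeta+\delta$ with $j\in\mathbb Z$ and $\delta\in\operatorname{Pic}Y$. Since $\zeta^3=0$ numerically,
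\[
(j\zeta+\delta)(2\nu\zeta+H_Y)^{n-1}=2(n-1)\nu^2\bigl(j+(n-2)\,\delta H_Y^{n-3}\bigr).
\]
So all degrees are integer multiples of $\deg\zeta$. Let $\cV=\Omega_{\PP^2}$ with its natural linearisation, and let $\cJ=\det\widetilde\cV$. Then $\deg\cJ=-3\deg\zeta$. Consequently every semistable sheaf of rank two with determinant $\cJ$ is stable.

If $F$ is a linearised stable sheaf of rank two with $c_1=-3$, then $\widetilde F$ is stable. Indeed, a nonzero map from $\cO(j)\boxtimes\delta'$ to the pull-back of $F^{\vee\vee}$ on $\PP^2\times Y'$ forces $j\le-2$ and $H^0(Y',\delta'^{-1})\ne0$.

\subsection{Smoothing}
For $x\in\ell$, the fibre of $\cV$ splits as $\C_+(x)\oplus\C_-(x)$ under $\sigma$. Thus $\widetilde\cV|_{Z_x}=\cO\oplus\eta$. For an ordered tuple $\mathbf x=(x_1,\dots,x_{2k})$ of distinct points of $\ell$, define
\[
F_{\mathbf x}=\ker\Bigl(\cV\longrightarrow\bigoplus_{j\le k}\C_+(x_j)\oplus\bigoplus_{j>k}\C_-(x_j)\Bigr).
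\]
These are linearised stable sheaves.

\begin{lemma}\label{lem:smooth}
There is a smooth bundle $E$ on $X$ such that $[\widetilde F_{\mathbf x}]\in\overline M^\mu(E,\cJ)$ for all $\mathbf x$.
\end{lemma}

\begin{proof}
The moduli space $\cN$ of stable sheaves on $\PP^2$ with the Chern classes of $F_{\mathbf x}$ is smooth, and it is fine because $c_1$ is odd. Its fixed locus $\cN^\sigma$ is smooth, with tangent spaces $\Ext^1(F,F)^\sigma$. The choice of a linearisation defines an \'etale double cover of $\cN^\sigma$, which carries a linearised universal family. The space of tuples $\mathbf x$ is connected. So all the $F_{\mathbf x}$ lie in one connected component $\cN_0$ of this cover, and $\cN_0$ is irreducible.

We show that $\cN_0$ contains a vector bundle. Let $F=F_{\mathbf x}$. Near $x_j$ choose coordinates with $\sigma(y_1,y_2)=(y_1,-y_2)$. Then $F=\mathfrak m\epsilon\oplus\cO\epsilon'$, where $\epsilon,\epsilon'$ are $dy_1,dy_2$ in some order. The generators $y_1\epsilon,\ y_2\epsilon,\ \epsilon'$ satisfy the single relation $(y_2,-y_1,0)$. The involution acts on this relation with the same sign as on $\epsilon'$. Hence the first order deformation $(y_2,-y_1,s)$ defines an invariant class $\kappa_j\in\mathcal Ext^1(F,F)_{x_j}$.

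We have $H^2(\mathcal Hom(F,F))=H^2(\mathcal End\,\cV)=0$, by Serre duality and stability. So $\Ext^1(F,F)\to H^0(\mathcal Ext^1(F,F))$ is surjective. By averaging, $(\kappa_j)_j$ has an invariant preimage. Take an arc in $\cN_0$ with this tangent vector. Near $x_j$ the family over the arc is presented by a relation
\[
(y_2+sg_1,\ -y_1+sg_2,\ sg_3),\qquad g_3(x_j,0)\ne0 .
\]
For small $s\neq0$ the last entry does not vanish near $x_j$, so the sheaf is locally free.

The vector bundles therefore form a dense connected open subset of $\cN_0$. The corresponding bundles on $X$ are stable. They have determinant $\cJ$, since the linearisation of $\det F$ is locally constant, and they have a single smooth type $E$. The classifying morphism $\cN_0\to\Mmu$ thus takes values in $\overline M^\mu$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:III}}
Fix $2k$ distinct points of $\ell$ and let $\mathbf x$ run through their orderings. We obtain $\binom{2k}k$ sheaves $\widetilde F_{\mathbf x}$. They are pairwise nonisomorphic, as the quotients $\widetilde F_{\mathbf x}^{\vee\vee}/\widetilde F_{\mathbf x}$ show. All of them have the same image
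\[
p=\Bigl(\widetilde\cV,\ \sum Z_{x_j}\Bigr)
\]
under $\overline\Phi$. We must show that they are distinct in $\Mmu$.

Let $M'$ be the weak normalisation of the Gieseker moduli space with these Chern classes and determinant. Since semistability implies stability, $\cZ\to M'$ is a principal $\mathsf{PGL}(V)$-bundle, and a power of $\mathscr L_{n-1}$ descends to $M'$. So $\Mmu$ is the Proj of the section ring of a semiample line bundle on the projective scheme $M'$. In particular, $M'\to\Mmu$ has connected fibres. By \eqref{eq:factor} and Proposition~\ref{prop:inj}, the fibre through $\widetilde F_{\mathbf x}$ lies in
\[
\mathfrak F=\{F\in M':\gamma(F)=p\}.
\]
It suffices to show that $\mathfrak F$ is finite, for then this fibre is a single point.

Let $F\in\mathfrak F$ and $Q=\widetilde\cV/F$. Write $P_Y$ for the Hilbert polynomial of $\cO_{Z_x}$, which is independent of $x$. Every line bundle on $Z_x$ of order at most two has this Hilbert polynomial, so that of $Q$ is $2kP_Y$. Modulo its maximal subsheaf of dimension less than $n-2$, the sheaf $Q$ is a sum of pure sheaves $Q_j$ of generic length one along the $Z_{x_j}$. Each $Q_j$ is therefore a torsion free rank one quotient of $\cO\oplus\eta$ on $Z_{x_j}$.

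The kernel of $\cO\oplus\eta\to Q_j$ is reflexive of rank one, hence a line bundle, and it maps injectively to $\cO$ or to $\eta$. So its Hilbert polynomial is at most $P_Y$, with equality only if this map is an isomorphism. In that case the kernel is one of the two summands, because there are no nonzero maps between $\cO$ and $\eta$. Thus the Hilbert polynomial of $Q_j$ is at least $P_Y$, with equality for exactly two quotients. Comparing with $2kP_Y$, we see that $Q=\bigoplus Q_j$ and that equality holds for every $j$. Hence $\mathfrak F$ has at most $2^{2k}$ elements.\qed

\subsection{Proof of Corollary \ref{cor:IV}}
Choose pairwise disjoint open neighbourhoods $U_1,U_2,\dots$ of the points of $\overline\Phi^{-1}(p)$. There are at least two of them. Since $\overline\Phi$ is closed, $p$ has a neighbourhood $U$ with $\overline\Phi^{-1}(U)\subset\bigcup U_j$. As $M^s$ is dense in $\overline M^\mu$, there are points $p_1\in U_1\cap M^s$ and $p_2\in U_2\cap M^s$ whose images are arbitrarily close to $p$. No path in $U\cap\Ms$ joins them, since such a path would lift to $\bigcup U_j$.

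Suppose that $\Mb$ were the completion of a length metric on $\Ms$, where infinite distances are allowed. Choose $\varepsilon$ so that the ball of radius $3\varepsilon$ about $p$ lies in $U$, and take $p_1,p_2$ within distance $\varepsilon$ of $p$. They are joined in $\Ms$ by a path of length less than $2\varepsilon$. This path lies in $U$, a contradiction.\qed

\end{document}
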